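\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
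\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{abstract}
The period map from Torelli space to the Siegel upper half space becomes proper once curves of compact type are added. Hain asked for the CW-dimension of the resulting manifold $\cT_g^c$, which he showed to lie between $2g-4$ and $\lfloor 7g/2\rfloor-4$. His topological Schottky problem asks for the homotopy type of its image, the closed Jacobian locus $\cJ_g^c$.

We prove that $\cT_g^c$ has CW-dimension exactly $\lfloor 7g/3\rfloor-4$ for all $g\ge3$. We also prove that $\cJ_g^c$ is simply connected in every genus and has CW-dimension exactly $2g-3$ for $g\ge4$. In both cases the top homology group has infinite rank.
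\end{abstract}

\title[The dimension of Torelli space of compact type]{The CW-dimension of Torelli space of compact type and of the Jacobian locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}\label{sec:intro}

A compact Riemann surface of genus $g$ with a symplectic basis of its first homology has a period matrix, which is a point of the Siegel upper half space $\fh_g$. The moduli space of such \emph{framed} curves is the \emph{Torelli space} $\cT_g$, a classifying space for the Torelli group $\cI_g$. By the Torelli theorem, the image $\cJ_g$ of the period map $\cT_g\to\fh_g$ is the quotient of $\cT_g$ by the involution $\sigma$ that negates the framing. The Schottky problem asks for a description of $\cJ_g$.

The topology of $\cT_g$ has been studied for a long time. Mess \cite{Mes92} used the period map to prove that $\cI_2$ is free of infinite rank. Bestvina, Bux and Margalit \cite{BBM10} proved that $\cI_g$ has cohomological dimension $3g-5$. Gaifullin proved that $H_k(\cT_g;\ZZ)$ has infinite rank for $2g-3\le k\le 3g-6$ \cite{Gai18}, and recently that it is finitely generated for $k\le g-2$ \cite{Gai26}.

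The period map is not proper on $\cT_g$. It extends to a proper map on the complex manifold $\cT_g^c$ of framed stable curves of compact type, whose image is the closure $\cJ_g^c$ of $\cJ_g$ in $\fh_g$. Much less is known about these two spaces. One has $\cJ_g^c=\fh_g$ for $g\le3$, while $\cJ_4^c$ is the zero locus of Schottky's modular form \cite{Igu81}. Hain posed the following problems.

\begin{question}[{\cite[\S4]{Hai06}}]\label{q:hain}
\leavevmode
\begin{enumerate}
\item What is the homological dimension, or the CW-dimension, of $\cT_g^c$?
\item (Topological Schottky problem.) What is the homotopy type of $\cJ_g^c$?
\end{enumerate}
\end{question}

The \emph{CW-dimension} $\dim_{\mathrm{CW}}X$ is the least dimension of a CW complex homotopy equivalent to $X$. Let $\cT^c_{g,n}$ be the analogue of $\cT_g^c$ with $n$ marked points. Using the fact that $\cJ_g^c$ is Stein, Hain proved
\[
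2g-4+2n\le\dim_{\mathrm{CW}}\cT^c_{g,n}\le\Big\lfloor\frac{7g}{2}\Big\rfloor-4+2n,
\qquad \dim_{\mathrm{CW}}\cJ_g^c\le 3g-3 .
\]
He singled out $\cT_3^c$ and $\cJ_4^c$ as the first interesting cases, and suggested in a footnote that $\cJ_g^c$ is not simply connected in general. There has since been progress on other problems from his list \cite{BMP15,Kor15,Gai18}, but we know of no improvement of these bounds.

We do three things.
\begin{enumerate}
\item[(1)] We answer Question~\ref{q:hain}(i) exactly, with any number of marked points (Theorem~\ref{thm:torelli}).
\item[(2)] We find the fundamental group, the CW-dimension and the top homology group of $\cJ_g^c$ (Theorem~\ref{thm:jacobian}).
\item[(3)] For use in both proofs, we find the cohomological dimension of $\cT_g^c$ relative to its boundary (Theorem~\ref{thm:relative}).
\end{enumerate}

\begin{theorem}\label{thm:torelli}
For $g\ge3$ and $n\ge0$,
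\[
\dim_{\mathrm{CW}}\cT^c_{g,n}=\Big\lfloor\frac{7g}{3}\Big\rfloor-4+2n .
\]
The integral homology of $\cT^c_{g,n}$ in this degree is free abelian of infinite rank.
\end{theorem}

\begin{remark}
In particular $\cT_3^c$ has CW-dimension $3$. Hain also asked about the cohomology at infinity $H^k_\infty(\cT_g^c)$, the direct limit of the cohomology of the complements of compact sets. Put $D=\lfloor 7g/3\rfloor-4$. Theorem~\ref{thm:torelli} and Poincar\'e duality show that this group vanishes for $D<k<6g-7-D$, and is not finitely generated for $k=D$ and $k=6g-7-D$.
\end{remark}

For the Jacobian locus we prove the following.

\begin{theorem}\label{thm:jacobian}
The space $\cJ_g^c$ is simply connected for every $g$. For $g\ge4$,
\[
\dim_{\mathrm{CW}}\cJ_g^c=2g-3,
\]
and $H_{2g-3}(\cJ_g^c;\ZZ)$ is free abelian of infinite rank.
\end{theorem}

\begin{remark}
Thus the Schottky hypersurface in $\fh_4$, which has complex dimension $9$, is homotopy equivalent to a simply connected $5$-dimensional complex and to no finite complex. Theorem~\ref{thm:jacobian} answers Question~\ref{q:hain}(ii) only in part: we do not compute the homology in degrees $2,\dots,2g-4$.
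\end{remark}

\subsection*{Main techniques: a relative vanishing theorem}

Write $\partial\cT_g^c=\cT_g^c\smallsetminus\cT_g$ and let $j\colon\cT_g\to\cT_g^c$ be the inclusion. Artin vanishing on Stein spaces shows that the cohomology of $\cT_g^c$ relative to $\partial\cT_g^c$ vanishes above degree $3g-3$. This bound can be lowered by exactly $g$.

\begin{theorem}[Relative Vanishing Theorem]\label{thm:relative}
Let $g\ge2$.
\begin{enumerate}
\item For every local system $\cL$ on $\cT_g$ we have $H^i(\cT_g^c,j_!\cL)=0$ for $i>2g-3$.
\item If $g\ge3$, the image of $H^{2g-3}(\cT_g^c,\partial\cT_g^c;\QQ)\to H^{2g-3}(\cT_g;\QQ)$ is infinite-dimensional. If $g\ge4$, so is the $\sigma$-invariant part of this image.
\end{enumerate}
\end{theorem}

We prove (i) by induction on $g$. A variant of the complex of cycles of \cite{BBM10} reduces the problem to the strata of $\overline{\cM}_g$ with nonseparating nodes. On a suitable covering space of such a stratum, the limit periods define a proper map to a Stein manifold, with finite fibres in the interior. This is a local form of the extension of the Torelli map to the toroidal boundary \cite{Nam76}, whose fibres were determined by Caporaso and Viviani \cite{CV11}. We prove the form we need directly. Artin vanishing along the fibres of the period map of the normalized curve then reduces us to lower genus. Passing to the universal cover of an abelian variety in order to apply Artin vanishing is an idea found in \cite{BSS18}.

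The classes in (ii) come from real cells in the moduli space of $g$-nodal rational curves, and we detect them by hypergeometric integrals. Gaifullin's abelian cycles in the same degree \cite{Gai18} cannot be used for this purpose, because they involve separating twists and vanish in $\cT_g^c$.

\subsection*{Outline}
Section~\ref{sec:prelim} sets up relative dimension, the stratifications that we use, and two lemmas on multicurves. The two parts of Theorem~\ref{thm:relative} are proved in Sections~\ref{sec:vanishing} and~\ref{sec:classes}. We deduce Theorem~\ref{thm:torelli} in Section~\ref{sec:torelli} and Theorem~\ref{thm:jacobian} in Section~\ref{sec:jacobian}.

\subsection*{Conventions}
We work over $\CC$ with the analytic topology, and the dimension of an analytic space is its complex dimension. A local system is a locally constant sheaf of abelian groups, with no finiteness condition. The letter $j$ always denotes an inclusion and $j_!$ extension by zero. We fix a closed oriented surface $\Sigma$ of genus $g$ and put $H=H_1(\Sigma;\ZZ)$. The locus of smooth curves in $\cT^c_{g,n}$ is $\cT_{g,n}$. We have $\cT^c_{0,n}=\overline{\cM}_{0,n}$. We put $\cT_1=\cT_1^c=\fh_1$ and let $\fh_0$ be a point.

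\section{Preliminaries}\label{sec:prelim}

\subsection{Relative dimension}

Suppose that a group $G$ acts freely and simplicially on a pair of polyhedra $(X,X')$. Let $\cd_G(X,X')$ be the least $d$ such that $H^i_G(X,X';L)=0$ for all $i>d$ and all $G$-modules $L$. Equivalently, it is the least $d$ such that $C_*(X,X')$ is chain homotopy equivalent to a complex of projective $\ZZ G$-modules in degrees $0,\dots,d$. Hence $\cd$ does not increase on passing to a subgroup, and it is subadditive under products of pairs. We need a version of this notion for sheaves.

\begin{definition}
Let $X$ be a locally finite polyhedron and $U\subset X$ a difference of closed subpolyhedra, for instance a difference of closed analytic subsets of an analytic space. The \emph{relative dimension} $\rd_X(U)$ is the least $d$ such that $H^i(X,j_!\cL)=0$ for all $i>d$ and all local systems $\cL$ on $U$. We write $\rd(\cT_{h,n})$ when $X=\cT^c_{h,n}$.
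\end{definition}

By Wall's theorem \cite[Theorem E]{Wal65}, if $X$ is connected and $\rd_X(X)\le d$ with $d\ge3$, then $\dim_{\mathrm{CW}}X\le d$.

\begin{lemma}\label{l:rd}
\leavevmode
\begin{enumerate}
\item If a proper map $f\colon X'\to X$ sends $U'$ homeomorphically onto $U$, then $H^*(X',j_!\cL)=H^*(X,j_!\cL)$. In particular $\rd_{X'}(U')=\rd_X(U)$.
\item If instead $f$ restricts to a fibre bundle $U'\to U$ whose fibre is a manifold of real dimension $e$, then $\rd_{X'}(U')\le\rd_X(U)+e$.
\item $\rd_{X\times X'}(U\times U')\le\rd_X(U)+\rd_{X'}(U')$.
\item Let $\{U_\alpha\}$ be a locally finite partition of $X$. Suppose that $X$ has a finite filtration by closed subsets such that each $U_\alpha$ is open and closed in one of the successive differences. If a sheaf $\cF$ satisfies $H^i(X,j_!(\cF|_{U_\alpha}))=0$ for all $\alpha$, then $H^i(X,\cF)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
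In (i) and (ii) we have $Rf_*j_!\cL=j_!R(f|_{U'})_!\cL$. In (ii) the sheaves $R^q(f|_{U'})_!\cL$ are locally constant and vanish for $q>e$.

For (iii), remove from $\overline U$ an open regular neighbourhood of $\overline U\smallsetminus U$. This leaves a polyhedron $U_0$ with collared frontier $\partial U_0$, and there is a proper map $U_0\to\overline U$ that sends $U_0\smallsetminus\partial U_0$ homeomorphically onto $U$. Do the same for $U'$. By (i), the claim becomes the subadditivity of $\cd$ for the universal covers of these pairs.

Part (iv) follows from the long exact sequences of the filtration, since cohomology turns locally finite direct sums into products.
\end{proof}

We use Artin vanishing in the following form: if $X$ is a Stein space and $\cF$ is a sheaf of abelian groups that is locally constant along a complex analytic stratification, then $H^i(X,\cF)=0$ for $i>\dim X$. No finiteness condition on the stalks is needed; see \cite[Theorem 10.3.8]{KS90} and \cite[Corollary 6.1.2]{Sch03}.

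\begin{lemma}\label{l:stein}
Let $X\to B$ be a proper holomorphic map to a Stein space and $D\subset X$ a closed analytic subset. If every point of $X\smallsetminus D$ is isolated in its fibre, then $\rd_X(X\smallsetminus D)\le\dim X$.
\end{lemma}

\begin{proof}
Let $X\to X'\to B$ be the Stein factorization. Then $X'$ is Stein, the image $D'$ of $D$ is closed analytic, and $X\smallsetminus D$ maps homeomorphically onto $X'\smallsetminus D'$. Apply Lemma~\ref{l:rd}(i) and Artin vanishing.
\end{proof}

\subsection{Strata and the period map}\label{subsec:strata}

The space $\cT^c_{g,n}$ is a complex manifold that covers the stack of stable $n$-pointed curves of compact type, and its boundary is a normal crossing divisor \cite[\S2]{Hai06}. Its strata are indexed by stable trees together with an orthogonal decomposition $H=\bigoplus_vV_v$ indexed by the vertices. If the vertex $v$ has genus $h_v$ and valence $n_v$, the stratum is $\prod_v\cT_{h_v,n_v}$, and its closure is the closed submanifold $\prod_v\cT^c_{h_v,n_v}$.

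Let
\[
\cT^c_{g,n}\xrightarrow{\ f\ }\cS_g\longrightarrow\cJ_g^c
\]
be the Stein factorization of the period map. A period matrix determines the decomposition of $H$ and the framed components of positive genus, each up to the sign of its framing. This follows from the Torelli theorem and the uniqueness of the decomposition of a principally polarized abelian variety into indecomposable factors. The curves with given framed components of positive genus form a compact set, and this set is connected, because one can move all the special points on each such component together.

A point of $\cS_g$ is therefore an orthogonal decomposition of $H$ into nonzero summands, with a smooth curve framed by each summand. In particular $\cS_g$ does not depend on $n$. Fixing the decomposition gives a stratum $S\cong\prod_i\cT_{h_i}$ of $\cS_g$. Its closure is the image of the natural proper map $\prod_i\cT^c_{h_i}\to\cS_g$, so Lemma~\ref{l:rd} gives
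\begin{equation}\label{eq:stratum}
\rd_{\cS_g}(S)\le\sum_i\rd(\cT_{h_i}).
\end{equation}

On each stratum of $\cT^c_{g,n}$ the map $f$ forgets the special points and the rational components. It is a submersion and a fibre bundle onto a stratum of $\cS_g$. Since $Rf_*=Rf_!$, filtering by strata shows that $Rf_*$ preserves the property that all cohomology sheaves are locally constant on strata. All of this applies equally to products of the maps $f$.

\subsection{Multicurves and the bordification}\label{subsec:multicurves}

A \emph{multicurve} is a possibly empty set of pairwise disjoint isotopy classes of essential nonperipheral simple closed curves. Choose one element in each pair $\pm a$ of nonzero elements of $H$. For a multicurve $N$ on $\Sigma$, let $[N]\subset H$ be the set of chosen classes of its nonseparating components. Homologous components thus contribute a single element.

Let $\bX$ be Harvey's bordification of the Teichm\"uller space of $\Sigma$; see \cite{Har81} and \cite[Chapter XV]{ACG11}. It is a manifold with corners, and its quotient by the mapping class group is the real oriented blow-up of $\overline{\cM}_g$ along the boundary. Its closed faces $\bX_N$ are indexed by the multicurves $N$ and are contractible. The intersection $\bX_N\cap\bX_{N'}$ is $\bX_{N\cup N'}$ if $N\cup N'$ is a multicurve, and is empty otherwise. Twisting along $N$ makes $\bX_N$ a principal $\RR^N$-bundle over the product of the bordifications for the components of $\Sigma\smallsetminus N$.

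Let $\bX^{\sep}$ be the union of the faces $\bX_c$ with $c$ separating. Deleting the faces $\bX_c$ with $c$ nonseparating does not change the homotopy type of the pair $(\bX,\bX^\sep)$. The quotient of what remains by $\cI_g$ is the real oriented blow-up of $\cT_g^c$. So if $\cL$ is the local system given by an $\cI_g$-module $L$, then
\begin{equation}\label{eq:bordification}
H^*(\cT_g^c,j_!\cL)=H^*_{\cI_g}(\bX,\bX^{\sep};L).
\end{equation}

The next lemma is equivalent to Vautaw's description of the multitwists in $\cI_g$ \cite{Vau02}.

\begin{lemma}\label{l:squares}
For every multicurve $N$, the elements $a^2\in\Sym^2H$ with $a\in[N]$ are linearly independent.
\end{lemma}

\begin{proof}
Keep one curve for each element of $[N]$. The dual graph then has no cut with one or two edges, since the classes in a cut sum to zero with suitable signs. By Menger's theorem, each edge $e$ lies on two cycles that share no other edge; if $e$ is a loop, take it twice. Lift these cycles to $z,z'\in H$. The quadratic form $a\mapsto(a\cdot z)(a\cdot z')$ is nonzero on the class of $e$ and zero on the other elements of $[N]$.
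\end{proof}

The following is a version, with punctures allowed, of the contractibility of the complex of cycles \cite{BBM10}. The argument with maps to the circle is adapted from Hatcher \cite{Hat08}.

\begin{lemma}\label{l:poset}
Let $F$ be a closed oriented surface, let $F^\circ\subset F$ be the complement of a finite set, with $\chi(F^\circ)<0$, and let $x\in H_1(F;\ZZ)$. Let $\cP$ be the poset of multicurves on $F^\circ$ whose real span in $H_1(F;\RR)$ contains $x$. Then $\cP$ is contractible.
\end{lemma}

\begin{proof}
If $x=0$, the empty multicurve is a least element. Let $x\neq0$. The poset is nonempty, since $x$ is a multiple of the class of a simple closed curve. We show that for every finite $\cP_0\subset\cP$ the inclusion $|\cP_0|\to|\cP|$ is null-homotopic.

Fix a complete hyperbolic metric of finite area on $F^\circ$. For each simple closed geodesic $c$ choose a closed $1$-form $\alpha_c$ dual to $c$, supported in its standard collar and pulled back from the signed distance to $c$. Disjoint geodesics have disjoint collars. For $N\in\cP_0$ choose a real combination $\alpha_N$ of the forms $\alpha_c$, $c\in N$, that is dual to $x$.

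Let $\Delta\supset|\cP_0|$ be the full simplex with vertex set $\cP_0$. For $t\in\Delta$, integrating $\sum t_N\alpha_N$ from a base point gives a smooth map $f_t\colon F\to\RR/\ZZ$. By Sard's theorem and compactness there are a finite cover of $\Delta$ by convex open sets $O_i$ and distinct points $\theta_i\in\RR/\ZZ$ with the following property: for $t\in O_i$, the point $\theta_i$ is a regular value of $f_t$ and is not the image of a puncture. The level set $f_t^{-1}(\theta_i)$ represents $x$. After discarding trivial, peripheral and repeated components it gives an element $N_i\in\cP$, which is independent of $t\in O_i$.

If $\bigcap_{i\in J}O_i\ne\emptyset$, then $\bigcup_{i\in J}N_i\in\cP$, because distinct level sets are disjoint. This defines an order-preserving map from the simplices of the nerve of the cover to $\cP$. With a partition of unity we obtain a map $\phi\colon\Delta\to|\cP|$.

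Suppose that $t$ lies in a simplex of $|\cP_0|$ with largest vertex $N$. Then every regular level curve of $f_t$ is parallel to a component of $N$. Hence both $t$ and $\phi(t)$ lie in the cone $|\cP_{\le N}|$. By the carrier lemma the inclusion is homotopic to the restriction of $\phi$, which is null-homotopic because it extends to $\Delta$.
\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

In this section we prove Theorem~\ref{thm:relative}(i), in the form
\begin{equation}\label{eq:induction}
\rd(\cT_h)\le\dim\cT_h-h\qquad(h\ge1).
\end{equation}
This holds for $h=1$ because $\fh_1$ is contractible. We fix $g\ge2$ and assume \eqref{eq:induction} for all $h<g$.

\subsection{A Stein model for a boundary stratum}\label{subsec:model}

Let $M$ be a nonempty multicurve on $\Sigma$ all of whose components are nonseparating. Put $A=[M]$, let $W\subset H\otimes\QQ$ be its span, and let $r=\dim W$. Let $\Sigma_v$ be the components of $\Sigma\smallsetminus M$, regarded as surfaces of genus $h_v$ with $n_v$ punctures. Then $\sum h_v=g-r<g$. Put
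\[
Y=\prod_v\cT^c_{h_v,n_v},\qquad \cS=\prod_v\cS_{h_v},\qquad \fh=\prod_v\fh_{h_v},
\]
so that $\dim Y=3g-3-|M|$. The period map factors as $Y\xrightarrow{f}\cS\to\fh$.

For a puncture $p$ of $\Sigma_v$, let $a_p\in\pm A$ be the class of a positively oriented loop around $p$. A boundary divisor $D$ of $Y$ splits the punctures of some $\Sigma_v$ into a possibly empty set $I$ and its complement. The class in $H$ of its vanishing cycle is $a_D=\pm\sum_{p\in I}a_p\in W$. We call $D$ \emph{allowed} if $a_D\in\pm A\cup\{0\}$.

For $z\in H$, the divisor $\sum_p(a_p\cdot z)\,p$ has degree zero on each component. Its Abel--Jacobi image extends over curves of compact type to a map $s_z\colon Y\to\cX$, where $\cX\to\fh$ is the product of the universal abelian varieties. Choose $z_1,\dots,z_r\in H$ that induce a basis of $W^*$. They give a map from $Y$ to the $r$-th fibre power $\cX^r$ over $\fh$, which is proper because $Y\to\fh$ is. The universal cover of $\cX^r$ is
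\[
B=\fh\times\CC^{r(g-r)}.
\]
Let $\widetilde Y=Y\times_{\cX^r}B$. It is a covering space of $Y$ and is proper over $B$. Let $U\subset\widetilde Y$ be the complement of the boundary divisors that are not allowed, and let $U^\circ\subset U$ be the complement of all the boundary divisors.

\begin{lemma}\label{l:model}
The map $U\to B$ lifts to a proper holomorphic map $\Phi\colon U\to B\times(\CC^*)^m$ such that every point of $U^\circ$ is isolated in its fibre.
\end{lemma}

\begin{proof}
Let $\theta$ be the class of the symmetric theta divisor on $\cX$, trivialized along the zero section. Hain's formula (\cite{Hai13}, and \cite{GZ14} for the statement in the rational Picard group) gives
\[
2s_z^*\theta\sim_\QQ\sum_p(a_p\cdot z)^2\psi_p-\sum_D(a_D\cdot z)^2D .
\]
On a factor of genus zero the left side vanishes, and the formula follows from the relations expressing $\psi_p+\psi_{p'}$ as the sum of the boundary divisors that separate $p$ from $p'$. If $z$ is an integral combination of $z_1,\dots,z_r$, then on $\widetilde Y$ the left side is pulled back from the contractible Stein manifold $B$, and so is trivial. Squares of linear forms span the quadratic forms. Hence for every rational quadratic form $Q$ on $W$,
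\begin{equation}\label{eq:relation}
\sum_pQ(a_p)\psi_p\sim_\QQ\sum_DQ(a_D)D\qquad\text{on }\widetilde Y.
\end{equation}

Let $Q_1,\dots,Q_m$ be a basis of the space of forms vanishing on $A$. After scaling them, \eqref{eq:relation} gives meromorphic functions $u_k$ on $\widetilde Y$ with divisor $\sum Q_k(a_D)D$. These are units on $U$, and we take them as the last $m$ coordinates of $\Phi$.

Let $y\in\widetilde Y\smallsetminus U$. The vanishing cycles of the boundary divisors through $y$ form a multicurve together with $M$. By Lemma~\ref{l:squares}, some form vanishes on $A$ and is positive on $a_D$ for every divisor $D$ through $y$ that is not allowed. So some Laurent monomial in the $u_k$ is holomorphic near $y$ and vanishes at $y$. A sequence in $U$ converging to $y$ therefore leaves every compact subset of $(\CC^*)^m$. Since $\widetilde Y\to B$ is proper, so is $\Phi$.

The class $\kappa=12\lambda+\sum\psi_p-\delta$ is ample on $\prod_v\overline{\cM}_{h_v,n_v}$, where $\delta$ is the total boundary \cite{Cor93}. The Hodge class $\lambda$ is trivial on $Y$, since it is pulled back from $\fh$. By Lemma~\ref{l:squares} there is a form that equals $1$ on $A$. Substituting it in \eqref{eq:relation} gives
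\[
\kappa\sim_\QQ-\sum_{a_D=0}D\qquad\text{on }U.
\]
Suppose that an irreducible compact analytic set $Z\subset U$ of dimension $k\ge1$ meets $U^\circ$. It is finite over its image in the moduli space, so $\kappa$ is ample on $Z$. But then
\[
0<\kappa^k\cdot Z=-\sum_{a_D=0}\kappa^{k-1}\cdot D\cdot Z\le0,
\]
a contradiction. The fibres of $\Phi$ are compact, so this proves the last assertion.
\end{proof}

\begin{proposition}\label{prop:U}
$\rd_U(U^\circ)\le\dim Y-(g-r)$.
\end{proposition}

\begin{proof}
Let $\cL$ be a local system on $U^\circ$, let $e\colon U\to Y$ be the projection, and put $\cG=Re_*j_!\cL$. Near any point, $Y$ is the product of a polydisc in the stratum through that point and a normal polydisc. Both $U$ and $\cL$ are locally pulled back from the second factor. Hence the cohomology sheaves of $\cG$ are locally constant on strata, and the formation of $\cG$ commutes with restriction to a complex submanifold transverse to the strata. By \S\ref{subsec:strata}, each $R^qf_*\cG$ is locally constant on the strata of $\cS$. We claim that
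\begin{equation}\label{eq:stalk}
(R^qf_*\cG)|_S=0\qquad\text{for }q>\dim Y-\dim S
\end{equation}
for every stratum $S$.

It suffices to check this at one point. The map $S\to\fh$ has finite fibres, so it is an immersion at some $s\in S$. Choose an affine subspace through the image of $s$ that is complementary to the tangent space of $S$, and let $\Pi\subset\fh$ be a small ball in it, centred at that image. Let $\Omega\subset\cS$ be the connected component of the preimage of $\Pi$ that contains $s$, and put $Y'=f^{-1}(\Omega)$. As $\Pi$ shrinks, $Y'$ shrinks to the compact fibre $f^{-1}(s)$.

Every stratum of $Y$ that meets this fibre submerses onto $S$. So for small $\Pi$, the set $Y'$ is a submanifold of dimension $\dim Y-\dim S$ transverse to the strata. By proper base change,
\[
(R^qf_*\cG)_s=\varinjlim_\Pi H^q(Y',\cG|_{Y'})=\varinjlim_\Pi H^q(e^{-1}(Y'),j_!\cL).
\]
The restriction of $\Phi$ to $e^{-1}(Y')$ is a proper map to the Stein manifold $\Pi\times\CC^{r(g-r)}\times(\CC^*)^m$. Lemmas~\ref{l:model} and~\ref{l:stein} now give \eqref{eq:stalk}.

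By \eqref{eq:stratum} and the induction hypothesis, $\rd_\cS(S)\le\dim S-(g-r)$ for every $S$. Lemma~\ref{l:rd}(iv) and \eqref{eq:stalk} then show that $H^p(\cS,R^qf_*\cG)=0$ for $p+q>\dim Y-(g-r)$. These groups form a spectral sequence converging to $H^*(U,j_!\cL)$.
\end{proof}

Let $G$ be the stabilizer of $M$ in $\cI_g$. Let $\partial_A\bX_M$ be the union of the faces $\bX_{M\cup\{c\}}$ for which $c\notin M$ has class in $\pm A\cup\{0\}$.

\begin{proposition}\label{prop:face}
$\cd_G(\bX_M,\partial_A\bX_M)\le2g-3-|A|+r$.
\end{proposition}

\begin{proof}
The group $G$ preserves each component of $M$ with its orientation, and each $\Sigma_v$ \cite[Corollary 1.8]{Iva92}. So there is an exact sequence
\[
1\to\Lambda\to G\to\overline G\to1,
\]
where $\overline G$ lies in the product of the pure mapping class groups of the $\Sigma_v$, and $\Lambda$ consists of the multitwists about $M$ that lie in $\cI_g$. A multitwist $\prod T_c^{k_c}$ lies in $\cI_g$ exactly when $\sum k_c[c]^2=0$. By Lemma~\ref{l:squares}, $\Lambda$ is free abelian of rank $|M|-|A|$.

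Let $\widehat\Sigma_v$ be the closed surface obtained by filling in the set $P_v$ of punctures of $\Sigma_v$. The image of the restriction map $H\to H_1(\widehat\Sigma_v,P_v)$ contains $H_1(\widehat\Sigma_v)$, and $G$ acts trivially on this image. Hence $\overline G\subset\prod_v\pi_1(\cT_{h_v,n_v})$. The monodromy of $s_z$ along an element $\varphi$ of this product is $(\varphi_*b_v-b_v)_v$, where $b_v\in H_1(\widehat\Sigma_v,P_v)$ is any class with boundary $\sum_p(a_p\cdot z)p$. Up to sign, the restriction of $z$ is such a class. So this monodromy vanishes on $\overline G$. In other words, $\overline G$ lies in the fundamental group $G'$ of a component of $U^\circ$.

Let $(\overline\bX,\partial_A\overline\bX)$ be the quotient of $(\bX_M,\partial_A\bX_M)$ by $\RR^M$. A curve in $\Sigma_v$ whose class lies in $W$ is separating in $\widehat\Sigma_v$, so the codimension one faces in $\partial_A\overline\bX$ are exactly those lying over allowed divisors. Deleting the other codimension one faces and dividing by $G'$ gives the real oriented blow-up of a component of $U$. As in \eqref{eq:bordification}, Proposition~\ref{prop:U} gives
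\[
\cd_{\overline G}(\overline\bX,\partial_A\overline\bX)\le\cd_{G'}(\overline\bX,\partial_A\overline\bX)\le\rd_U(U^\circ)\le2g-3-|M|+r.
\]
Finally, $\bX_M/G\to\overline\bX/\overline G$ is a fibre bundle with fibre $\RR^M/\Lambda$. Its spectral sequence adds at most $|M|-|A|$ to this bound.
\end{proof}

\subsection{Reduction to the boundary}\label{subsec:reduction}

Fix a nonzero $x\in H$. Call a set $A\subset H$ \emph{admissible} if it has the form $[N]$ and its real span contains $x$. For such a set, of rank $r$, put
\[
\bX(A)=\bigcup_{[N]\supset A}\bX_N,\qquad E_A=\Big\{w\in\RR^A:\sum_aw_aa=x\Big\}.
\]
Then $E_A$ is an affine space of dimension $|A|-r$, and $E_{A'}\subset E_A$ when $A'\subset A$. Form the locally finite union
\[
\bZ=\bigcup_A\bX(A)\times E_A .
\]
The group $\cI_g$ acts on it through the first factor. Let $\bZ^\sep$ be the preimage of $\bX^\sep$.

\begin{lemma}\label{l:Z}
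The projection $(\bZ,\bZ^\sep)\to(\bX,\bX^\sep)$ is a homology equivalence.
\end{lemma}

\begin{proof}
By Mayer--Vietoris, it suffices to show that the preimage of $\bX_K$ is acyclic for every possibly empty multicurve $K$ of separating curves. Let $\cP_K$ be the poset of multicurves $N\supset K$ with $[N]$ admissible. The preimage of $\bX_K$ maps onto $\bigcup_{N\in\cP_K}\bX_N$. Its fibre over a point in the interior of the face $\bX_N$ is $E_{[N]}$, and the preimage of a small conical neighbourhood of that point retracts radially onto this fibre. So the preimage of $\bX_K$ has the homology of $\bigcup_{N\in\cP_K}\bX_N$.

By the nerve lemma this union is homotopy equivalent to $|\cP_K|$. The multicurve $K$ splits $H$ as a direct sum indexed by the components of $\Sigma\smallsetminus K$. Hence $\cP_K$ is a product of posets of the kind in Lemma~\ref{l:poset}, and it is contractible.
\end{proof}

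\begin{proof}[Proof of Theorem~\ref{thm:relative}(i)]
Let $A$ be admissible of rank $r$. Filter $\bX(A)$ by the closed subsets $\bX(A)_{\ge k}$ on which at least $k$ of the pinched curves have class in $\pm A$. Relative to $\bX^\sep$, the graded pieces are the pairs $(\bX_M,\partial_A\bX_M)$, where $M$ runs over the multicurves of nonseparating curves with $[M]=A$. By Shapiro's lemma and Proposition~\ref{prop:face},
\[
\cd_{\cI_g}\big(\bX(A),\bX(A)\cap\bX^\sep\big)\le2g-3-\dim E_A .
\]

Now filter $\bZ$ by the closed subsets on which $w$ has at most $k$ nonzero coordinates. Relative to $\bZ^\sep$, the graded pieces are the pairs
\begin{equation}\label{eq:pieces}
\big(\bX(A),\bX(A)\cap\bX^\sep\big)\times(E_A,E_A'),
\end{equation}
where $E'_A\subset E_A$ is the locus on which some coordinate vanishes. Each of them has $\cd_{\cI_g}\le2g-3$. Hence $\cd_{\cI_g}(\bZ,\bZ^\sep)\le2g-3$. Lemma~\ref{l:Z} and \eqref{eq:bordification} complete the induction.
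\end{proof}

\section{Classes in degree \texorpdfstring{$2g-3$}{2g-3}}\label{sec:classes}

In this section we prove Theorem~\ref{thm:relative}(ii). Let $g\ge3$ and $d=2g-3$. Cohomology has rational coefficients unless others are shown.

\subsection{Nodal rational curves}

Let $M=\{c_1,\dots,c_g\}$ be a multicurve with connected complement. Write $A=[M]=\{a_1,\dots,a_g\}$, and let $G$ be the stabilizer of $M$ in $\cI_g$. As in \cite{BBM10}, the vanishing theorem lets us extend classes of top degree from a stabilizer.

\begin{lemma}\label{l:extend}
The image of $H^d(\cT_g^c,\partial\cT_g^c)\to H^d(\cI_g)\to H^d(G)$ contains the image of $H^d_G(\bX_M,\partial_A\bX_M)\to H^d(G)$.
\end{lemma}

\begin{proof}
Take $x=a_1+\dots+a_g$ in \S\ref{subsec:reduction}. Then $E_A$ is a point and $E'_A$ is empty, so $\bX(A)$ is a closed subspace of $\bZ$. The pair $(\bZ,\bZ^\sep\cup\bX(A))$ is filtered by the remaining pieces \eqref{eq:pieces}, so its equivariant cohomology vanishes in degree $d+1$. Therefore the restriction
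\[
H^d_{\cI_g}(\bX,\bX^\sep)\to H^d_{\cI_g}\big(\bX(A),\bX(A)\cap\bX^\sep\big)
\]
is surjective. Since $|M|=|A|$, the group $H^d_G(\bX_M,\partial_A\bX_M)$ is a direct factor of the equivariant cohomology of $\bX(A)$ relative to the union of $\bX(A)\cap\bX^\sep$ and $\bX(A)_{\ge g+1}$. So each of its classes gives a class in the target above with the same restriction to $H^d(G)$.
\end{proof}

Write $\cM=\cM_{0,2g}$, with marked points $p_i,q_i$ coming from the two sides of $c_i$. It has dimension $d$. For a set $I$ of marked points, let $\eps_i(I)$ be $1$ if $I$ contains $p_i$ but not $q_i$, let it be $-1$ if $I$ contains $q_i$ but not $p_i$, and let it be $0$ otherwise. The vanishing cycle of the boundary divisor $\delta_I\subset\overline{\cM}_{0,2g}$ has class $\pm\sum\eps_i(I)a_i$. So $\delta_I$ is allowed exactly when $\eps(I)$ has at most one nonzero entry. Put $\ell=\binom g2$ and consider the $\ell$ cross-ratios
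\[
u_{ik}=\frac{(p_i-p_k)(q_i-q_k)}{(p_i-q_k)(q_i-p_k)}\qquad(i<k).
\]
The order of $u_{ik}$ along $\delta_I$ is $\eps_i(I)\eps_k(I)$. Let
\[
\widetilde\cM=\{(y,w)\in\cM\times\CC^\ell:\ \exp(w_{ik})=u_{ik}(y)\text{ for all }i<k\}.
\]
This is a $\ZZ^\ell$-cover of $\cM$. It is connected, as one sees from the divisors $\delta_{\{p_i,p_k\}}$.

The mapping classes that fix each oriented curve $c_i$ are generated by twists about curves disjoint from $M$. A product of such twists acts on $H$ through the corresponding sum of squares $(\sum\eps_ia_i)^2$. The coefficients of the $a_i^2$ in this sum can be cancelled, in a unique way, by twists about the $c_i$. The other coefficients record the winding numbers of the $u_{ik}$. It follows that $G=\pi_1(\widetilde\cM)$ and $H^*(G)=H^*(\widetilde\cM)$.

Choose a hyperelliptic involution of $\Sigma$ that reverses each $c_i$. It normalizes $G$ and induces $\sigma$ on $\cT_g$. On $\widetilde\cM$ it induces an involution, also written $\sigma$, that lifts the involution $\iota$ of $\cM$ exchanging $p_i$ with $q_i$ for all $i$. Since $u_{ik}\circ\iota=u_{ik}$ and $\ZZ^\ell$ is torsion-free, there is only one such lift, namely $\sigma(y,w)=(\iota y,w)$.

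\subsection{Real cells and their periods}

Order the marked points cyclically as
\[
p_1,p_2,p_3,q_1,q_2,q_3\quad(g=3),\qquad
p_1,p_2,p_3,\dots,p_g,q_2,q_1,q_3,\dots,q_g\quad(g\ge4).
\]
An \emph{interval} is a set $I$ of cyclically consecutive points with $2\le|I|\le2g-2$. For $s\in\RR^\ell$ put $s_I=\sum_{i<k}s_{ik}\eps_i(I)\eps_k(I)$. This number does not change when $I$ is replaced by its complement.

\begin{lemma}\label{l:positive}
There is an $s\in\RR^\ell$ with $s_I>0$ for every interval $I$. In particular, $\delta_I$ is not allowed when $I$ is an interval.
\end{lemma}

\begin{proof}
For $k\ge3$ put $\Theta_k(y)=y_1y_2+\dots+y_{k-1}y_k-y_ky_1$. Consider first the standard order $p_1,\dots,p_k,q_1,\dots,q_k$. For a set $I$ of $m$ consecutive points, $\Theta_k(\eps(I))$ equals $m-1$ if $1\le m<k$, and $k-2$ if $m=k$. So it is positive on every interval for the standard order. This settles the case $g=3$.

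For $g\ge4$ define $s$ by
\[
\sum_{i<k}s_{ik}\eps_i\eps_k=\Theta_{g-1}(\eps_1+\eps_2,\eps_3,\dots,\eps_g)+C\eps_1\eps_2,
\]
with $C$ large. Collapsing each of the blocks $\{p_1,p_2\}$ and $\{q_2,q_1\}$ to a point gives the standard order with $k=g-1$. Let $I$ be an interval.

Suppose that $I$ splits neither block, so that $\eps_1=\eps_2$. If these are nonzero, then $s_I>0$ for large $C$. If they are zero, then $I$ or its complement misses both blocks and is an interval for the standard order.

Suppose that $I$ splits exactly one block. Then $I$ or its complement contains exactly one of the four points of the blocks. We have $\eps_1\eps_2=0$, and this set again collapses to an interval for the standard order.

If $I$ splits both blocks, then $I$ or its complement is $\{p_2,\dots,p_g,q_2\}$, and $s_I=g-3>0$.
\end{proof}

Let $\Delta\subset\cM(\RR)$ be the cell on which the points lie in the chosen order. We recall some standard facts; see \cite{Bro09}. The closure $\overline\Delta\subset\overline{\cM}_{0,2g}$ is an associahedron. It meets $\delta_I$ exactly when $I$ is an interval, and it is locally an orthant in coordinates adapted to these divisors. There is a rational $d$-form $\omega$ on $\overline{\cM}_{0,2g}$ with no zeros, with simple poles exactly along these divisors, and with iterated residue $\pm1$ at each vertex of $\overline\Delta$. It is real on $\Delta$, and we use it to orient $\Delta$.

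Let $O\subset\RR^\ell$ be the open set on which $s_I>0$ for all intervals and $s_I>-1$ for all $I$. Put $\rho=1$ if $g=3$, and $\rho=1+\iota^*\omega/\omega$ if $g\ge4$. The function $\rho$ is regular near $\overline\Delta$. So
\[
F(s)=\int_\Delta\rho\prod_{i<k}|u_{ik}|^{s_{ik}}\;\omega
\]
converges and is continuous on $O$. The next proof uses the familiar leading term of such integrals; compare \cite{Miz17}.

\begin{lemma}\label{l:integral}
$F$ is not identically zero on $O$.
\end{lemma}

\begin{proof}
Take $s$ as in Lemma~\ref{l:positive}. Then $ts\in O$ for small $t>0$. Use a partition of unity on $\overline\Delta$ and the identity $\int_0^1y^{ta-1}dy=1/(ta)$. Only the vertices contribute to the term of order $t^{-d}$, and
\[
\lim_{t\to0}t^dF(ts)=\sum_{v}\rho(v)\prod_{\delta_I\ni v}s_I^{-1},
\]
where $v$ runs over the vertices of $\overline\Delta$. If $g=3$, this is positive. Let $g\ge4$. The iterated residues of $\iota^*\omega$ are $0$ or $\pm1$, so $\rho(v)\in\{0,1,2\}$. The set $\{p_2,p_3\}$ is an interval and $\{q_2,q_3\}$ is not. Hence $\iota^*\omega$ has no pole along $\delta_{\{p_2,p_3\}}$, and $\rho=1$ on that facet. So the limit is again positive.
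\end{proof}

We now pair twisted cycles with twisted forms, as in the theory of hypergeometric integrals \cite{AK11}.

\begin{proof}[Proof of Theorem~\ref{thm:relative}(ii)]
Choose a lift $\widetilde\Delta\subset\widetilde\cM$ of $\Delta$. It is a properly embedded oriented submanifold of real codimension $d$. Let $\Xi$ be the locally finite cycle $\widetilde\Delta$ if $g=3$, and $\widetilde\Delta+\sigma\widetilde\Delta$ if $g\ge4$. Let $\xi\in H^d(\widetilde\cM)$ be its Poincar\'e dual.

By Lemma~\ref{l:positive}, both $\overline\Delta$ and $\iota\overline\Delta$ miss a neighbourhood of the allowed divisors. So all the translates $\gamma\xi$, for $\gamma\in\ZZ^\ell$, come from $H^d_G(\bX_M,\partial_A\bX_M)$. They are $\sigma$-invariant if $g\ge4$. The restriction map in Lemma~\ref{l:extend} commutes with $\sigma$, so it suffices to show that these translates are linearly independent.

Let $R=\QQ[\ZZ^\ell]$, with fraction field $\mathbb K$, and suppose that a nonzero $P\in R$ kills $\xi$. Let $\widehat\cM$ be the real oriented blow-up of $\overline{\cM}_{0,2g}$ along its boundary. The closure of $\Xi$ defines a class
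\[
\widehat\xi\in H_d(\widehat\cM,\partial\widehat\cM;R)\cong H^d(\cM;R).
\]
Its $R$-valued pairing with a cycle $z\in H_d(\widetilde\cM)$ has the numbers $\langle\gamma\xi,z\rangle$ as its coefficients. Hence $P\widehat\xi$ pairs to zero with every $z$, and so it vanishes in $H^d(\cM;\mathbb K)=H^d(\cM;R)\otimes_R\mathbb K$. After replacing $P$ by a nonzero multiple, we may assume that $P\widehat\xi=0$. Then for every $m\geq 1$, the image of $P\,\Xi$ in the finite cover $\cM_m=\widetilde\cM/m\ZZ^\ell$ is zero in locally finite homology.

Let $s\in O$ be rational with common denominator $m$. The form $\eta=\exp(\sum s_{ik}w_{ik})\,\omega$ descends to $\cM_m$. The inequalities that define $O$ say that $\eta$ is square integrable. It therefore extends to a holomorphic $d$-form on a smooth compactification of $\cM_m$ with normal crossing boundary. It restricts to zero on the boundary for dimension reasons, so it defines a class in $H^d_c(\cM_m;\CC)$. Pairing this class with $P\,\Xi$ gives
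\[
0=\Big|\int_{P\,\Xi}\eta\Big|=\big|P(e^{2\pi\sqrt{-1}\,s})\big|\cdot|F(s)|.
\]
Here we used that $\sigma$ preserves $w$, and that the imaginary part of $w$ is constant on $\widetilde\Delta$.

By Lemma~\ref{l:integral} and continuity, $P(e^{2\pi\sqrt{-1}\,s})$ vanishes on a nonempty open subset of $\RR^\ell$. Hence $P=0$, a contradiction.
\end{proof}

\section{The dimension of Torelli space of compact type}\label{sec:torelli}

In this section we prove Theorem~\ref{thm:torelli}. Theorem~\ref{thm:relative}(i) and Lemma~\ref{l:rd}(ii), applied to the maps that forget the marked points, give
\begin{equation}\label{eq:vertex}
\rd(\cT_{h,n})\le
\begin{cases}2h-3+2n&\text{if }h\ge2,\\ 2h-4+2n&\text{if }h\le1.\end{cases}
\end{equation}
These inequalities alone give the upper bound $\lfloor5g/2\rfloor-4+2n$. To obtain the sharp bound we remove the extra unit in genus two by merging strata.

For $n\ge1$, let $\cT^+_{2,n}\subset\cT^c_{2,n}$ be the open set of curves that are either smooth, or consist of two elliptic curves with all the marked points on one of them.

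\begin{lemma}\label{l:genus2}
The relative dimension of $\cT^+_{2,n}$ in $\cT^c_{2,n}$ is at most $2n$.
\end{lemma}

\begin{proof}
The forgetful map $f\colon\cT^+_{2,n}\to\cT_2^c=\fh_2$ is a surjective submersion with fibres of real dimension $2n$. For a local system $\cL$, the cohomology in question is $H^*(\fh_2,Rf_!\cL)$. The sheaves $R^qf_!\cL$ vanish for $q>2n$ and are locally constant on strata. The strata are $\cT_2$, which has relative dimension at most $1$, and disjoint closed copies of $\fh_1\times\fh_1$. So these sheaves have no cohomology above degree $1$. It remains to show that $H^1(\fh_2,R^{2n}f_!\cL)=0$.

The fundamental group of a fibre over $\cT_2$ has normal image in $\pi_1(\cT^+_{2,n})$. The quotient is a quotient of $\pi_1(\cT_2)$ in which the meridians of all the boundary components die, because $f$ has local sections. Since $\fh_2$ is simply connected, this quotient is trivial.

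Let $L_0$ be the group of coinvariants of $\cL$ under $\pi_1(\cT^+_{2,n})$. Integration along the fibres gives a map from $R^{2n}f_!\cL$ to the constant sheaf $L_0$. At a point with fibre $F$, it is the natural map $H_c^{2n}(F;\cL)=H_0(F;\cL)\to L_0$. This is surjective everywhere, and it is bijective over $\cT_2$ by the previous paragraph. The kernel is therefore a local system on the copies of $\fh_1\times\fh_1$. Neither the kernel nor the constant sheaf $L_0$ has higher cohomology, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:upper}
For $g\ge3$, the cohomology of every local system on $\cT^c_{g,n}$ vanishes above degree $2g-4+2n+\lfloor g/3\rfloor$.
\end{proposition}

\begin{proof}
Call an edge of a stable tree a \emph{tail} if one of its sides is a single vertex of genus one with no marked point. Contracting all the tails of the tree of a stratum, and adding the corresponding summands of $H$, gives the \emph{core} of the stratum. For a vertex $v$ of the core, let $h_v$ be its genus, $n_v$ its valence, and $k_v$ the number of tails contracted into it. Call $v$ \emph{special} if $h_v=2$ and $k_v\le1$.

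Group the strata into \emph{pieces}. Two strata lie in the same piece if they have the same core, the same special vertices, and the same tails, with their summands of $H$, at all the other vertices. A piece is an open subset of the closure of a stratum, and has the form
\[
\prod_{v\text{ special}}\cT^+_{2,n_v}\times\prod_{v\text{ not special}}\big(\cT_{h_v-k_v,\,n_v+k_v}\times\fh_1^{k_v}\big).
\]

Assign to a piece the pair consisting of the number of edges of its core and the number of tails at nonspecial vertices. Order these pairs lexicographically. A degeneration either enlarges the core, or keeps the core and adds tails. So the pair does not decrease under degeneration, and it stays the same only within a piece. Hence Lemma~\ref{l:rd}(iv) applies to the partition into pieces.

If $v$ is not special and $h_v-k_v\ge2$, then $h_v\ge3$. So by \eqref{eq:vertex} and Lemma~\ref{l:genus2}, the factor at $v$ has relative dimension at most $2h_v-4+2n_v$ if $h_v\le2$, and at most $2h_v-3+2n_v$ if $h_v\ge3$. The core is a tree, so
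\[
\sum_v(2h_v-4+2n_v)=2g-4+2n.
\]
At most $\lfloor g/3\rfloor$ vertices have $h_v\ge3$. We conclude by Lemma~\ref{l:rd}(iii) and (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
Put $D=\lfloor7g/3\rfloor-4+2n$. Then $D\ge3$, so Proposition~\ref{prop:upper} and Wall's theorem give $\dim_{\mathrm{CW}}\cT^c_{g,n}\le D$. In particular $H_D(\cT^c_{g,n};\ZZ)$ is free. It remains to show that $H^D(\cT^c_{g,n};\QQ)$ is infinite-dimensional.

Write $g=3p+r$ with $0\le r\le2$. Take a chain of $p$ vertices of genus three, and attach $r$ tails and the $n$ marked points to the first vertex. Let $i\colon Y\to\cT^c_{g,n}$ be the inclusion of the closure of a stratum with this tree. It has codimension $p-1+r$. The Euler class of its normal bundle is $\mathbf e=\prod(-\psi-\psi')$, where the product is over the edges and $\psi,\psi'$ are the cotangent classes at the two branches. The forgetful map
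\[
\pi\colon Y\to Y_0=(\cT_3^c)^p\times\fh_1^r
\]
is a proper map of complex manifolds, with general fibre of dimension $2(p-1)+r+n$.

Let $\beta$ be the product of the classes $\psi+\psi'$ at the $p-1$ edges of the chain and the classes $\psi$ at the $n$ marked points. Then $\pi_!(\mathbf e\beta)$ is a constant $c$. Up to sign, $c$ is a sum of degrees of monomials in the $\psi$ classes on a general fibre. These degrees are nonnegative because the $\psi$ classes are nef. One of the monomials is the product of the $\psi$ classes at all the special points of the genus three components, and its degree is positive by the dilaton equation. Thus $c\ne0$.

For $\alpha\in H^{3p}(Y_0;\QQ)$, the self-intersection and projection formulas give
\[
\pi_!\,i^*\,i_!(\pi^*\alpha\cdot\beta)=\pi_!(\pi^*\alpha\cdot\mathbf e\beta)=c\,\alpha .
\]
So $\alpha\mapsto i_!(\pi^*\alpha\cdot\beta)$ is injective. It takes values in degree
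\[
3p+2(p-1+n)+2(p-1+r)=7p+2r-4+2n=D .
\]
By Theorem~\ref{thm:relative}(ii), $H^3(\cT_3^c;\QQ)$ is infinite-dimensional. Hence so is $H^{3p}(Y_0;\QQ)$.
\end{proof}

\section{The Jacobian locus}\label{sec:jacobian}

In this section we prove Theorem~\ref{thm:jacobian}. We begin with the fundamental group, which is controlled by the fibres of the period map.

\begin{proposition}\label{prop:simply}
$\cJ_g^c$ is simply connected.
\end{proposition}

\begin{proof}
We may assume $g\ge4$. Let $\cJ'\to\cJ_g^c$ be a connected covering space. We construct a section.

The group $\pi_1(\cT_g^c)$ is a quotient of $\cI_g$, which is generated by bounding pair maps of genus one \cite{Joh79}. Such a map is obtained by pushing a one-holed torus around a simple loop on a surface of genus $g-1$. In $\cT_g^c$, the corresponding loop is freely homotopic to the loop obtained by attaching a fixed elliptic curve to a fixed curve of genus $g-1$ at a moving point. The period map is constant on this loop. So the pullback of $\cJ'$ to $\cT_g^c$ is a trivial covering, and the period map lifts to $\cJ'$. The lift is constant on connected components of fibres, so it descends to a continuous map $l\colon\cS_g\to\cJ'$.

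Two points of $\cS_g$ with the same image in $\cJ_g^c$ lie in the same stratum $S=\prod_i\cT_{h_i}$. They differ by an automorphism $\tau$ of $S$ that negates some of the framings. The maps $l$ and $l\circ\tau$ are lifts of the same map on the connected space $S$. They agree at any tuple of hyperelliptic or elliptic curves, since $\tau$ fixes such a tuple. So they agree everywhere. Hence $l$ is constant on the fibres of the proper surjection $\cS_g\to\cJ_g^c$, and it descends to a section.
\end{proof}

Next we pass from $\cT_h$ to $\cJ_h=\cT_h/\sigma$. Put $d_h=\dim\cT_h-h$, so that $d_1=0$ and $d_h=2h-3$ for $h\ge2$.

\begin{lemma}\label{l:smith}
The group $H_i(\cT_h^c/\sigma,\partial\cT_h^c/\sigma;\ZZ)$ is zero for $i>d_h$ and free for $i=d_h$.
\end{lemma}

\begin{proof}
Put $(X,Z)=(\cT_h^c,\partial\cT_h^c)$, and let $(X^*,Z^*)$ be its quotient by $\sigma$. By \eqref{eq:induction}, $H^i(X,Z;L)=0$ for $i>d_h$ and every abelian group $L$. So the assertion holds for $(X,Z)$. This settles $h\le2$, where $\sigma$ acts trivially.

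Let $h\ge3$. By the transfer, $H_i(X^*,Z^*;k)=0$ for $i>d_h$ and every field $k$ of characteristic other than $2$. With coefficients in $\mathbb F_2$ there is the Smith exact sequence \cite[Chapter III]{Bre72}
\[
H_{i+1}(X^*,X^\sigma\cup Z^*)\to H_i(X^*,X^\sigma\cup Z^*)\oplus H_i(X^\sigma,Z^\sigma)\to H_i(X,Z).
\]
Since $X$ is finite-dimensional, descending induction shows that both middle groups vanish for $i>d_h$. The exact sequence of a triple then gives $H_i(X^*,Z^*;\mathbb F_2)=0$ for $i>d_h$.

By universal coefficients, $H_i(X^*,Z^*;\ZZ)$ is zero for $i>d_h$ and torsion-free for $i=d_h$. The transfer embeds the latter group in the free group $H_{d_h}(X,Z;\ZZ)$, so it is free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jacobian}]
The first assertion is Proposition~\ref{prop:simply}. Let $g\ge4$. Stratify $\cJ_g^c$ by the decomposition of $H$ given by the indecomposable factors of the abelian variety. A stratum has the form $\prod_i\cJ_{h_i}$ with $\sum h_i=g$. It is the homeomorphic image of $\prod_i(\cT_{h_i}/\sigma)$ under the proper map $\prod_i(\cT^c_{h_i}/\sigma)\to\cJ_g^c$.

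By Lemma~\ref{l:smith}, the chain complex of $(\cT_h^c/\sigma,\partial\cT_h^c/\sigma)$ is equivalent to a complex of free abelian groups in degrees at most $d_h$. So the extension by zero of a constant sheaf on a stratum has no cohomology above degree $\sum d_{h_i}\le2g-3$. By Lemma~\ref{l:rd}(iv), $H^i(\cJ_g^c;L)=0$ for $i>2g-3$ and every abelian group $L$. All local systems on $\cJ_g^c$ are constant, so Wall's theorem gives $\dim_{\mathrm{CW}}\cJ_g^c\le2g-3$. In particular $H_{2g-3}(\cJ_g^c;\ZZ)$ is free.

Finally, Lemma~\ref{l:rd}(i) and the transfer give
\[
H^{2g-3}(\cJ_g^c,\cJ_g^c\smallsetminus\cJ_g;\QQ)=H^{2g-3}(\cT_g^c,\partial\cT_g^c;\QQ)^\sigma .
\]
By Theorem~\ref{thm:relative}(ii), this group has infinite-dimensional image in $H^{2g-3}(\cT_g;\QQ)$. That map factors through $H^{2g-3}(\cJ_g^c;\QQ)$. Hence $H_{2g-3}(\cJ_g^c;\ZZ)$ has infinite rank, and the CW-dimension is exactly $2g-3$.
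\end{proof}

\end{document}
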